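\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\bbZ{\mathbb Z}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\cM{\mathcal M}
\newcommand\cT{\mathcal T}
\newcommand\pa{\partial}
\newcommand\one{\mathbf 1}
\newcommand\hx{\hat x}
\newcommand\tu{\widetilde u}
\newcommand\tf{\widetilde f}
\newcommand\Id{\operatorname{Id}}
\newcommand\supp{\operatorname{supp}}
\newcommand\curl{\operatorname{curl}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Dom{\operatorname{Dom}}
\newcommand\rad{\operatorname{rad}}
\newcommand\loc{\operatorname{loc}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
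\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{The Scattering Problem for Networks of Open Periodic Wave-Guides:\\
Limiting Absorption and Outgoing Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the time harmonic Maxwell equations in $\bbR^3$ for an arbitrary
junction of finitely many open, semi-infinite, periodic wave-guides. The
directions and periods of the channels are unrestricted, and the coefficients
are bounded, measurable, positive matrices. Outside a closed, countable set of
frequencies we prove the limiting absorption principle. The limit is the only
solution that splits into guided Bloch modes of positive flux and a remainder
satisfying the Silver--M\"uller condition in the mean. There is no singular
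continuous spectrum, and the same results hold for acoustic networks. Bragg
diffraction can trap rays between periodic channels, which obstructs the methods
used for translation invariant ones. The main new tool is a decomposition by
angular momentum, showing that non-parallel channels in $\bbR^3$ interact only
through short range terms.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper treats the scattering problem for an open wave-guide network whose
channels are periodic. Networks with translation invariant channels are the
subject of~\cite{EpI,EpII,EpMa,EMQV}. For two planar wave-guides meeting along a
line, Epstein shows in~\cite{EpII} that the scattered field is a sum of guided
modes and a radiation part that is outgoing, uniformly in the direction. We prove
a mean square version of this splitting, along with existence and uniqueness, for
Maxwell's equations in $\bbR^3$ with any number of periodic channels.

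We first describe the problem. The equations are
\begin{equation}\label{max}
\curl E-ik\mu H=K,\qquad \curl H+ik\epsilon E=J,
\end{equation}
where $k>0,$ and $\epsilon(x),\mu(x)$ are measurable, bounded, uniformly
positive, Hermitian matrices. A \emph{tube} about a line $\Gamma$ is a set
$\{\dist(x,\Gamma)\leq M\}.$ The medium is a \emph{periodic wave-guide} with axis
$\Gamma$ if $\epsilon=\mu=\Id$ outside a tube about $\Gamma,$ and both are
invariant under translation by some $L>0$ along $\Gamma.$

To define a \emph{periodic network} we take finitely many distinct unit vectors
$v_\alpha,$ and for each a periodic wave-guide with axis
$\Gamma_\alpha=\bbR v_\alpha$ and period $L_\alpha,$ trivial outside the tube of
radius $\rho_0.$ Outside a ball we require the medium to agree with the
$\alpha$th wave-guide in the \emph{channel}
$$\{x\cdot v_\alpha>0,\ \dist(x,\Gamma_\alpha)\leq\rho_0\},$$
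and to be the vacuum off the channels. Inside the ball it is arbitrary. Channels
may point in opposite directions, and the periods need not be commensurate.

A \emph{mode} of the $\alpha$th wave-guide is a non-zero solution $\phi=(E,H)$ of
its homogeneous equations that is square integrable over a period cell
$\{0<x\cdot v_\alpha<L_\alpha\},$ and satisfies
$\phi(x+L_\alpha v_\alpha)=e^{i\beta L_\alpha}\phi(x).$ The real number $\beta,$
defined modulo $2\pi/L_\alpha,$ is its \emph{quasi-momentum}. Its \emph{flux} is
$$P(\phi)=\frac{2}{L_\alpha}\Re\int_{\text{cell}}(E\times\overline H)\cdot
v_\alpha\,dx.$$
The mode is \emph{outgoing} if $P(\phi)>0,$ and \emph{incoming} if $P(\phi)<0.$

We measure fields at infinity with the spaces of Agmon and H\"ormander,
$$\cB^*=\Big\{u:\ \sup_{R\geq1}\frac1R\int_{B_R}|u|^2<\infty\Big\},\qquad
\cB^*_0=\Big\{u:\ \lim_{R\to\infty}\frac1R\int_{B_R}|u|^2=0\Big\}.$$
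We say that $u\in\cB^*$ is \emph{dispersed} from $\Gamma$ if its restriction to
every tube about $\Gamma$ belongs to $\cB^*_0.$

\begin{definition}\label{def1}
A field $U=(E,H)\in\cB^*$ is \emph{outgoing} if
\begin{equation}\label{split}
U=\sum_\alpha\one_{\{x\cdot v_\alpha>0\}}\sum_n\phi_{\alpha n}+U_{\rad},
\end{equation}
where, for each $\alpha,$ the $\phi_{\alpha n}$ are finitely many outgoing modes
with distinct quasi-momenta, $U_{\rad}$ is dispersed from every $\Gamma_\alpha,$
and, with $\hx=x/|x|,$
\begin{equation}\label{SM}
H_{\rad}-\hx\times E_{\rad}\in\cB^*_0,\qquad
E_{\rad}-H_{\rad}\times\hx\in\cB^*_0.
\end{equation}
\end{definition}

Let $L^2_s=\langle x\rangle^{-s}L^2(\bbR^3).$ Our main result is the following.

\begin{theorem}\label{thm1}
For every periodic network there is a closed, countable set
$\cE\subset[0,\infty)$ such that the following hold for
$k\in(0,\infty)\setminus\cE$ and $s>\frac12.$
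\begin{enumerate}
\item For $J,K\in L^2_s,$ the $L^2$-solution of~\eqref{max} at a frequency
$\zeta,$ $\Im\zeta>0,$ converges in $L^2_{-s}$ as $\zeta\to k.$ The convergence
holds in operator norm, and the limit is continuous in $k.$
\item The limit is outgoing, and is the only outgoing solution of~\eqref{max}.
\item If $\phi$ is an incoming mode of the $\alpha$th wave-guide, there is exactly
one solution $U$ with $J=K=0$ such that $U-\one_{\{x\cdot v_\alpha>0\}}\phi$ is
outgoing. The terms in the splitting~\eqref{split} of this difference satisfy
$$|P(\phi)|=\sum_{\alpha',n}P(\phi_{\alpha' n})+
\lim_{R\to\infty}\frac1R\int_{B_R}|U_{\rad}|^2.$$
\end{enumerate}
Moreover, the Maxwell operator of the network has no singular continuous
spectrum.
\end{theorem}

Nothing is assumed about the modes. They may have group and phase velocities of
opposite signs, be embedded in the radiation continuum, or sit at cut-off. The
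set $\cE$ is described in Theorem~\ref{thm2}, which also covers acoustic networks.

The results of~\cite{EpMa} rest on Vasy's analysis of three-body
operators~\cite{Vasy}. The strongest result we know for Maxwell networks is that
of Epstein, Mazzeo, Quinn and Vasy~\cite{EMQV}. They give microlocal radiation
conditions and uniqueness theorems for translation invariant channels with scalar
coefficients, assuming that group and phase velocities have the same sign. For a
single open periodic wave-guide, and its local perturbations, limiting absorption
principles and radiation conditions are due to Kirsch and Lechleiter~\cite{KL} and
Kirsch~\cite{Ki1,Ki2}; the spectrum of one such guide is studied
in~\cite{FK,BDKMY}. Kirsch~\cite{Ki3} treats the junction of an open and a closed
periodic guide. Periodic channels are proposed as a further problem
in~\cite{EGHQR}, and uniqueness for the related junction of two gratings is left
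open in~\cite{AGH}. Black and Malinovitch~\cite{BM} describe the scattering
states of general potentials concentrated near rays. As far as we know, existence
and uniqueness were not known even for a straight junction of two different open
periodic wave-guides. The form of Definition~\ref{def1} follows the conditions for
a single guide in~\cite{Nosich,CM,FJ,KL}.

Periodicity creates a geometric difficulty. A ray that meets a translation
invariant channel keeps its axial momentum, so $x\cdot\xi$ increases along every
broken ray. This underlies both the Mourre estimate and complex scaling. A
periodic channel can change the axial momentum by any multiple of $2\pi/L.$ If
two channels of period $L$ meet at an angle $\theta,$ and
$kL\sin(\theta/2)\in\pi\bbZ,$ then a ray orthogonal to the bisector can bounce
between them forever, at any distance from the junction. For large $kL$ the
diffraction orders are closely spaced, and rays can be trapped without any such
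coincidence. No function increases along all broken rays.

We use instead a feature of three dimensions. A wave scattered by a channel has
small angular momentum about that channel, so it is spread in the azimuthal
angle, and very little of it meets a second channel. In Section~\ref{sec3} we turn
this into an exact decomposition of any solution, in the spirit of
Faddeev's~\cite{Faddeev}. There is one term for each axis and one free term. Each
solves a model problem, with an error that is smaller than the solution by a
factor $|x|^{-9/8}.$ The model for an axis is a straight junction of two periodic
guides. Sections~\ref{sec4}--\ref{sec6} analyze this model, and
Section~\ref{sec7} assembles the pieces.

\subsection{Some Notation}
\begin{enumerate}
\item We write $r=|x|,$ $D=-i\nabla,$ and $\|\cdot\|_s$ for the norm of $L^2_s.$
The corresponding weighted Sobolev spaces are $H^m_s.$ For an operator $X,$
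$\Re X=\frac12(X+X^*).$
\item When an axis $\Gamma$ is fixed we use coordinates
$x=(y,z)\in\bbR^2\times\bbR,$ with $\rho=|y|$ the distance to $\Gamma,$ $\varphi$
the azimuthal angle, and dual variables $\xi=(\xi_y,\xi_z).$ We fix a smooth
function $\kappa(\rho),$ equal to $0$ for $\rho\leq\rho_1:=\rho_0+1$ and to $1$
for $\rho\geq\rho_0+2.$
\item A field $u\in\cB^*$ is \emph{confined} to $\Gamma$ if
$$\lim_{M\to\infty}\limsup_{R\to\infty}\frac1R\int_{B_R\cap\{\rho>M\}}|u|^2=0.$$
Modes are confined to their axes. A field that is both confined and dispersed
belongs to $\cB^*_0.$ If $u$ is confined and $w$ is dispersed, then
$R^{-1}\int_{B_R}|u||w|\to0.$ By Minkowski's inequality both classes are preserved
by convolution with a kernel that is integrable against every power of $r.$
\end{enumerate}

\section{Reduction to a First Order System}\label{sec2}
Following Picard~\cite{Pi2}, we embed Maxwell's equations in an elliptic system.
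Fields now take values in the exterior algebra $\Lambda\bbC^3.$ A \emph{medium} is
a measurable, bounded, uniformly positive, Hermitian matrix $W(x)$ that preserves
degrees; the vacuum is $W=\Id.$ Set $(u,v)=Wu\cdot\overline v$ and
$\langle u,v\rangle=\int(u,v)\,dx.$ Let $d$ be the exterior derivative with its
maximal domain, and $d^*$ its adjoint for this inner product. Then
$$\cD=d+d^*$$
is self-adjoint on $\Dom d\cap\Dom d^*.$ Solutions are always understood to lie
locally in this domain. For a real Lipschitz function $\theta,$
$$i[\cD,\theta]=c(\nabla\theta),\qquad c(\xi)=i(\xi\wedge{}-W^{-1}\iota_\xi W),$$
and $c(\xi)$ is bounded and self-adjoint. In the vacuum $\cD_0=c_0(D),$ where
\begin{equation}\label{cliff}
c_0(\xi)c_0(\xi')+c_0(\xi')c_0(\xi)=2\,\xi\cdot\xi',\qquad\text{so that }
\cD_0^2=-\Delta.
\end{equation}

We use three standard facts. First, bounded subsets of $\Dom\cD$ are precompact in
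$L^2_{\loc},$ see~\cite{Pi1}; we call this \emph{local compactness}. Second,
conjugation by slowly varying weights shows that $(\cD-i)^{-1}$ is bounded on
every $L^2_t.$ Third, an operator that is bounded on every $L^2_t$ is bounded on
$\cB^*$ and on $\cB^*_0,$ see~\cite[\S14.1]{Ho}.

If $k$ is real, $(\cD-k)u=f,$ $(\cD-k)v=g,$ and $\theta$ has compact support, we
have Green's identity
\begin{equation}\label{green}
\langle c(\nabla\theta)u,v\rangle=i\langle\theta u,g\rangle-i\langle\theta
f,v\rangle.
\end{equation}
For $u,v\in\cB^*$ and $f,g\in L^2_s,$ $s>\frac12,$ the choice $\theta=(1-r/R)_+$
gives
\begin{equation}\label{green2}
\lim_{R\to\infty}\frac1R\int_{B_R}(c(\hx)u,v)\,dx=i\langle f,v\rangle-i\langle
u,g\rangle.
\end{equation}

Periodic wave-guides, networks and modes are defined for $W$ as before. The flux is
$P(\phi)=L_\alpha^{-1}\int_{\text{cell}}(c(v_\alpha)\phi,\phi).$ Outgoing fields
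are defined by Definition~\ref{def1}, with~\eqref{SM} replaced by
\begin{equation}\label{SM2}
(1-c_0(\hx))u_{\rad}\in\cB^*_0.
\end{equation}

\begin{lemma}\label{lem.power}
If $u$ is outgoing and $(\cD-k)u=f\in L^2_s,$ $s>\frac12,$ then
\begin{equation}\label{power}
2\Im\langle u,f\rangle=\sum_{\alpha,n}P(\phi_{\alpha n})+
\lim_{R\to\infty}\frac1R\int_{B_R}|u_{\rad}|^2.
\end{equation}
In particular $u\in\cB^*_0$ if $f=0.$
\end{lemma}
\begin{proof}
Insert~\eqref{split} into~\eqref{green2}, with $v=u.$ Each guided term is confined
to its own axis and dispersed from the other lines, while $u_{\rad}$ is dispersed
from all of them. Terms from opposite channels have disjoint supports, and modes
with distinct quasi-momenta are orthogonal in the mean. All cross terms therefore
vanish in the limit. The term $\phi_{\alpha n}$ contributes $P(\phi_{\alpha n}),$
and~\eqref{SM2} identifies the contribution of $u_{\rad}.$
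\end{proof}

A \emph{straight junction} with axis $\Gamma$ is a medium equal to $W_+$ for $z>0$
and to $W_-$ for $z<0,$ where $W_\pm$ are periodic wave-guides with axis $\Gamma.$
Let $\Gamma_1,\dots,\Gamma_N$ be the distinct axes of a network. The one or two
channels along $\Gamma_j$ determine a straight junction $W_j;$ a missing channel
is taken to be the vacuum. We denote its operator by $\cD_j.$

\begin{theorem}\label{thm2}
For a periodic network $W$ there is a closed, countable set
$\cT\subset[0,\infty),$ containing $0,$ with the following properties.
\begin{enumerate}
\item[(a)] The eigenvalues of $\cD$ in $(0,\infty)\setminus\cT$ have finite
multiplicity and do not accumulate there. For $k$ in this set the outgoing
solutions of $(\cD-k)u=0$ are exactly the $L^2$-solutions.
\item[(b)] Let $\cE$ be the union of $\cT$ and the positive eigenvalues. For
$s>\frac12$ the resolvent $(\cD-\zeta)^{-1}:L^2_s\to L^2_{-s}$ extends, continuously
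in norm, from $\Im\zeta>0$ to $(0,\infty)\setminus\cE.$
\item[(c)] For $k\in(0,\infty)\setminus\cE$ and $f\in L^2_s,$ the field
$(\cD-k-i0)^{-1}f$ is the unique outgoing solution of $(\cD-k)u=f.$
\item[(d)] The operator $\cD$ has no singular continuous spectrum.
\end{enumerate}
The set $\cT$ is a union of sets determined separately by $W_1,\dots,W_N.$ It does
not depend on the junction region, or on the angles between the axes.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm1}, assuming Theorem~\ref{thm2}]
Let $W$ equal $1,\epsilon,\mu^{-1},1$ in degrees $0,1,2,3.$ Write $\cD=\cM+\cG,$
where $\cM$ is the part that exchanges degrees $1$ and $2.$ Both operators are
self-adjoint, and $\cM\cG=\cG\cM=0.$ If we regard $E$ as a $1$-form and $i\mu H$ as
a $2$-form, then~\eqref{max} reads
$$(\cM-k)u=F,\qquad u=(E,i\mu H),\quad F=(i\epsilon^{-1}J,K).$$
For such fields the two definitions of the flux agree, and~\eqref{SM2} is
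equivalent to~\eqref{SM}.

Put $F_1=(1+\cG^2)^{-1}F.$ The resolvents of $\cG$ also preserve weights, so
$F_1,\cG F_1\in L^2_s.$ We have $\cM(F-F_1)=0$ and
$\cD-\zeta=(1-\cG/\zeta)(\cM-\zeta),$ and hence
$$(\cM-\zeta)^{-1}F=(\cD-\zeta)^{-1}(F_1-\zeta^{-1}\cG F_1)-\zeta^{-1}(F-F_1).$$
This gives part 1, and shows that the limit is outgoing for $\cD.$ The limit has
no components of degree $0$ or $3.$ As its radiation part is dispersed, neither do
its modes, which are therefore Maxwell modes. Conversely, $\cM u=ku$ implies
$\cG u=0,$ so that $\cD u=ku.$ This gives the uniqueness in parts 2 and 3. On the
complement of its kernel $\cM$ is a restriction of $\cD,$ so it has no singular
continuous spectrum.

For part 3 let $\chi$ be a smooth conic cut-off, equal to $1$ near infinity in the
direction $v_\alpha,$ and vanishing near the junction and the other channels. The
decay estimate~\eqref{decay} below shows that $F=(\cM-k)(\chi\phi)\in L^2_1,$ and
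we take $\chi\phi-(\cM-k-i0)^{-1}F.$ For $k\notin\cT$ the flux is a definite form
on the modes of each quasi-momentum, see Definition~\ref{def.reg}. Thus $\phi$ does
not share its quasi-momentum with an outgoing mode of its channel, and the proof
of Lemma~\ref{lem.power} gives the balance of fluxes.
\end{proof}

\begin{remark}
For the acoustic equation $-\nabla\cdot a\nabla p-k^2np=F$ take $W=n$ in degree
$0,$ and $W=a$ in degree $1.$ Then $u=(p,k^{-1}\nabla p)$ solves
$(\cD-k)u=F/(kn),$ and~\eqref{SM2} is Sommerfeld's condition in the mean. The case
$a=\Id$ is the scalar model of~\cite{EpMa}, now with periodic channels.
\end{remark}

\section{Decoupling the Channels}\label{sec3}
Periodicity plays no role in this section. We use only that, outside a ball, $W$
agrees with $W_j$ in the tube of radius $\rho_0$ about $\Gamma_j,$ and is trivial
off these tubes.

\begin{proposition}\label{prop.dec}
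Let $t\in\bbR,$ and let $\zeta$ lie in a compact subset of $\bbC\setminus\{0\}.$ If
$u\in L^2_t$ and $(\cD-\zeta)u=f\in L^2_{t+9/8},$ then
$$u=u_\flat+\sum_{j=0}^Nu_j,\qquad(\cD_j-\zeta)u_j=g_j,$$
where $\cD_0$ is the vacuum operator, and
\begin{equation}\label{dec}
\|u_j\|_t\lesssim\|u\|_t,\qquad
\|u_\flat\|_{t+9/8}+\|g_j\|_{t+9/8}\lesssim\|u\|_t+\|f\|_{t+9/8}.
\end{equation}
The maps $u\mapsto u_j$ and $(u,f)\mapsto(u_\flat,g_j)$ are linear, independent of
$t,$ and Laurent polynomials in $\zeta.$ They are defined and satisfy~\eqref{dec}
for arbitrary $u$ and $f.$
\end{proposition}

A conic partition of unity would give~\eqref{dec} with $1$ in place of $\frac98.$
The additional $\frac18$ is what makes the errors short range.

\subsection{Two estimates for angular momentum}
Fix $j,$ and use $\Gamma_j$ as the axis. Rotations act on forms by pull-back, and
commute with $\cD_0$ and with radial functions. Their generators are
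$\cJ=x\times D+S,$ where the spin $S$ consists of constant matrices and is $0$ or
$1.$ Write the eigenvalues of $\cJ^2$ and $\cJ_z$ as $l(l+1)$ and $m.$ Let $\Pi$ be
the joint spectral projection onto
$$|m|\leq 2+l^{1/8},$$
and $\Pi^\perp=1-\Pi.$ These projections commute with $\cD_0,$ with $\Delta,$ and
with radial functions. The Cartesian components of a field with quantum numbers
$(l,m)$ are, on each sphere, spherical polynomials of degree at most $l+1.$ They
contain only harmonics $e^{im'\varphi}$ with $|m'-m|\leq1.$

We also need a cut-off that removes the other channels, and is thin in the angle
$\varphi.$ Let $\vartheta$ be the polar angle. Each half of each of the other axes
has angular coordinates $(\vartheta_*,\varphi_*),$ with $0<\vartheta_*<\pi.$ Choose
$b\in\cC_c^\infty(-1,1)$ equal to $1$ near $0,$ and set
$$\omega=\sum_*b\big((\vartheta-\vartheta_*)/\epsilon_0\big)\,
b\big(r^{1/2}(\varphi-\varphi_*)\big).$$
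Take $\epsilon_0$ small and $R_0$ large, so that $B_{R_0}$ contains the junction
and the following hold in $r\geq R_0.$ The terms have disjoint supports;
$\omega=1$ on the tubes of radius $\rho_0+3$ about the other axes; and $\omega=0$
on the same tube about $\Gamma_j.$

\begin{lemma}\label{lem.ang}
Let $T$ be a tube about $\Gamma_j,$ and let $v$ be supported in $r\geq R_0.$
\begin{enumerate}
\item[(i)] We have $\|\one_T\Pi^\perp v\|_{t+9/8}\lesssim\|v\|_{H^{18}_t}.$ If $v$
is supported in $T,$ then $\|\Pi^\perp v\|_{t+9/8}\lesssim\|v\|_{H^{18}_t}.$
\item[(ii)] We have $\|\Pi[\Delta,\omega]v\|_{t+9/8}\lesssim\|v\|_{H^2_t},$ with the
last norm taken over $\supp\nabla\omega.$
\end{enumerate}
\end{lemma}
\begin{proof}
As $\Pi$ commutes with radial cut-offs, it suffices to gain a factor $R^{-9/8}$ in
unweighted norms on each dyadic shell $r\sim R.$

(i) Write $\Pi^\perp=\Pi'+\Pi'',$ where $\Pi'$ is the part with $l\leq R^{1/2}.$ On
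a sphere, a component $g$ of a field in the range of $\Pi'$ has degree
$O(R^{1/2}),$ and only harmonics with $|m'|\geq2.$ It therefore vanishes to second
order at both poles. By Bernstein's inequality, at angular distance $\vartheta$
from a pole,
$$|g|\lesssim R\vartheta^2\|g\|_{L^\infty(S^2)}\lesssim
R^{3/2}\vartheta^2\|g\|_{L^2(S^2)}.$$
The tube meets the sphere in two caps of angular radius $O(1/R).$ Hence, on the
shell, $\|\Pi'\one_T\|=\|\one_T\Pi'\|\lesssim R^{-3/2}.$

On the range of $\Pi''$ we have $|m|>R^{1/16}.$ The operator $\cJ_z$ commutes with
$\one_T,$ and has bounded coefficients in $T.$ Since $\Pi''$ commutes with
$\Delta,$
$$\|\one_T\Pi''v\|\leq R^{-18/16}\|\one_T\cJ_z^{18}\Pi''v\|\lesssim
R^{-9/8}\|\Pi''v\|_{H^{18}}\lesssim R^{-9/8}\|v\|_{H^{18}}.$$
If $v$ is supported in $T,$ then
$\|\Pi''v\|\leq R^{-9/8}\|\cJ_z^{18}v\|\lesssim R^{-9/8}\|v\|_{H^{18}}.$

(ii) Let $h=[\Delta,\omega]v.$ All derivatives of $\omega$ are $O(R^{-1/2}),$ and
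the coefficients of $\cJ$ are $O(R).$ The part of $\Pi h$ with $l>R^2$ is thus
bounded by
$$R^{-2}\||\cJ|h\|\lesssim R^{-1}\|h\|_{H^1}\lesssim R^{-3/2}\|v\|_{H^2}.$$
The remaining part involves only the harmonics of $h$ with
$|m'|\leq M:=3+R^{1/4}.$ On $\supp\omega$ we have $\rho\sim R,$
$\pa_\varphi\omega=O(R^{1/2})$ and $\pa^2_\varphi\omega=O(R),$ while $\Delta\omega$
and the other two components of $\nabla\omega$ are $O(R^{-1}).$ Therefore
$$h=\pa_\varphi\big(2\rho^{-2}v\,\pa_\varphi\omega\big)+h_1,\qquad
|h_1|\lesssim R^{-1}(|v|+|\nabla v|).$$
The harmonics $|m'|\leq M$ of the first term have norm
$O(MR^{-3/2})\|v\|=O(R^{-5/4})\|v\|.$ On each circle about the axis $h_1$ is
supported in a set of angular measure $O(R^{-1/2}).$ By the Cauchy--Schwarz
inequality its harmonics $|m'|\leq M$ have norm
$$O\big((MR^{-1/2})^{1/2}\big)\|h_1\|=O(R^{-9/8})\|v\|_{H^1}.\qedhere$$
\end{proof}

\subsection{Proof of Proposition~\ref{prop.dec}}
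We first smooth $u$ and remove the junction. Let $Y=(\zeta-i)(\cD-i)^{-1},$ so that
$u=Yu+(\cD-i)^{-1}f.$ Choose a smooth $\chi(r),$ equal to $0$ for $r\leq R_0+1$ and
to $1$ for large $r.$ Then $u=u_\flat+\tu,$ with
$$\tu=\chi Y^{18}u,\qquad
u_\flat=(1-\chi)Y^{18}u+\sum_{n=0}^{17}Y^n(\cD-i)^{-1}f,$$
and
$$(\cD-\zeta)\tu=\tf:=\chi Y^{18}f+[\cD,\chi]Y^{18}u.$$
Both $u_\flat$ and $\tf$ satisfy the second bound in~\eqref{dec}. By interior
regularity for $\cD_0,$ the $H^{18}_t$-norm of $\tu,$ over the points at distance
more than $\rho_0+\frac12$ from every axis, is $O(\|u\|_t).$

Now fix $j\geq1,$ and let
$$w=(1-\omega)\tu-\frac1{2\zeta}[\cD_0,\omega]\tu.$$
This vanishes near the other channels and equals $\tu$ near $\Gamma_j.$ The second
term cancels the large commutator produced by the first. Indeed, from
$\cD_0[\cD_0,\omega]+[\cD_0,\omega]\cD_0=-[\Delta,\omega]$ we obtain
$$(\cD_0-\zeta)[\cD_0,\omega]\tu=-2\zeta[\cD_0,\omega]\tu-[\Delta,\omega]\tu
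-[\cD_0,\omega]\tf,$$
and so $(\cD_j-\zeta)w=f'+h,$ where
$$f'=(1-\omega)\tf+\frac1{2\zeta}[\cD_0,\omega]\tf,\qquad
h=\frac1{2\zeta}[\Delta,\omega]\tu.$$
Note that $\|\kappa w\|_{H^{18}_t}\lesssim\|u\|_t,$ and $\kappa h=h.$ We define
$$u_j=w-\kappa\Pi^\perp(\kappa w).$$
Because $\Pi$ commutes with $\cD_0,$ and $\cD_j=\cD_0$ near $\supp\kappa,$ we find
that $(\cD_j-\zeta)u_j$ equals
$$g_j:=f'-\kappa\Pi^\perp(\kappa f')+\kappa\Pi h-\kappa\Pi^\perp[\cD_0,\kappa]w
-[\cD_0,\kappa]\Pi^\perp(\kappa w).$$
The first two terms are bounded in $L^2_{t+9/8}$ by $\|\tf\|_{t+9/8}.$ Part (ii) of
Lemma~\ref{lem.ang} estimates the third, and part (i) the last two.

Finally set $u_0=\tu-\sum_{j\geq1}u_j.$ Within distance $\rho_1$ of $\Gamma_j$ we
have $u_j=\tu,$ and the other $u_{j'},$ $j'\geq1,$ are locally $H^{18}$ there. Off
the tubes of radius $\rho_0$ all the operators equal $\cD_0,$ and all the fields
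vanish in $B_{R_0}.$ It follows that $u_0\in H^1_{\loc},$ and
$\cD\tu=\sum_{j\geq0}\cD_ju_j.$ Thus $g_0=\tf-\sum_{j\geq1}g_j$ also
satisfies~\eqref{dec}.\qed

\section{Modes of a Periodic Wave-Guide}\label{sec4}
In this section $W$ is a periodic wave-guide with period $L,$ and $c_z=c(e_z).$
The Floquet transform decomposes $\cD$ into the self-adjoint operators
$$\cD(\beta)=\cD(0)+\beta c_z\quad\text{on }L^2(\bbR^2\times\bbR/L\bbZ).$$
The modes are the fields $e^{i\beta z}p$ with $0\neq p\in\ker(\cD(\beta)-k),$ and
their flux is $L^{-1}\langle c_zp,p\rangle.$ If also
$p'\in\ker(\cD(\beta')-k'),$ then
\begin{equation}\label{FH}
(k-k')\langle p,p'\rangle=(\beta-\beta')\langle c_zp,p'\rangle.
\end{equation}

\begin{definition}\label{def.reg}
A frequency $k>0$ is \emph{regular} if $kL\notin\pi\bbZ,$ and the form
$\langle c_zp,p\rangle$ is definite on $\ker(\cD(\beta)-k)$ for every real $\beta,$
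being positive for $\beta=k$ and negative for $\beta=-k.$ Otherwise $k$ is a
\emph{threshold}. The vacuum has no modes and admits every period, so we regard
each $k>0$ as regular for it.
\end{definition}

\begin{proposition}\label{prop.modes}
The thresholds, together with $0,$ form a closed, countable set. At a regular
frequency the span of the modes is finite dimensional.
\end{proposition}

This is the content of Lemmas~\ref{lem.count}--\ref{lem.fiber}. We first describe
$p\in\ker(\cD(\beta)-k)$ in $\rho>\rho_0.$ There the $\nu$th Fourier coefficient of
$p$ in $z$ solves
$$(\Delta_y-\gamma^2)p^\nu=0,\qquad\gamma^2=(\beta+2\pi\nu/L)^2-k^2.$$
If $\gamma^2<0$ we call $\nu$ \emph{open}; in this case $p^\nu=0$ in $\rho>\rho_0,$
by Rellich's theorem. Otherwise, for $\rho\geq\rho_1,$
\begin{equation}\label{bessel}
p^\nu=\sum_ma_me^{im\varphi}E_m(\gamma,\rho),\qquad
E_m(\gamma,\rho)=\frac{K_{|m|}(\gamma\rho)}{K_{|m|}(\gamma\rho_1)},
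\end{equation}
where $K_m$ is the modified Bessel function. The functions $E_m$ are continuous in
$\gamma\geq0,$ with $E_m(0,\rho)=(\rho_1/\rho)^{|m|},$ and
$$0<E_m(\gamma,\rho)\leq\min\{(\rho_1/\rho)^{|m|},e^{-\gamma(\rho-\rho_1)}\}.$$
If $\gamma=0,$ square integrability allows only $|m|\geq2.$ In all cases,
\begin{equation}\label{decay}
\langle y\rangle^{3/4}p\in L^2(\bbR^2\times\bbR/L\bbZ).
\end{equation}

\subsection{Counting thresholds and modes}
\begin{lemma}\label{lem.count}
The set of thresholds is countable.
\end{lemma}
\begin{proof}
Suppose that $(\beta(t),k(t))$ is a smooth arc, and that for uncountably many $t$
we are given a unit vector $p_t\in\ker(\cD(\beta(t))-k(t)).$ By separability some
pair $(t,p_t)$ is a limit of other such pairs. At this $t,$~\eqref{FH} gives
\begin{equation}\label{slope}
k'(t)=\beta'(t)\langle c_zp_t,p_t\rangle.
\end{equation}
We apply this to the lines $\beta=\pm k.$ It shows that, for all but countably
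many $k,$ every unit vector in $\ker(\cD(\pm k)-k)$ has
$\langle c_zp,p\rangle=\pm1.$

A form that is not definite has a null vector. It remains to consider the pairs
$(\beta,k),$ with $\beta\not\equiv\pm k$ modulo $2\pi/L,$ that carry a mode of flux
zero. Near such a pair the set of open $\nu$ is constant; let $\Pi_{\rm op}$ be the
projection onto these harmonics. Every mode nearby lies in the kernel of
$$X(\beta,k)=\cD(\beta)-k-i\one_{\{\rho>\rho_1\}}\Pi_{\rm op}.$$
This operator is Fredholm. To see this, let $p_n$ be unit vectors with
$p_n\rightharpoonup0$ and $Xp_n\to0.$ By local compactness $p_n\to0$ locally, so
$\|\kappa p_n\|\to1$ and $(\cD_0(\beta)-k-i\Pi_{\rm op})\kappa p_n\to0.$ This is
impossible, since the last operator is invertible on each harmonic, uniformly in
$\nu.$ The same argument applies to $X^*.$

For real $\beta$ and $\Im k>0$ the operator $X$ is invertible. Hence its index is
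zero, and a finite dimensional reduction shows that it fails to be invertible
exactly on the zero set of a holomorphic function that is not identically zero.
The real zeros lie in a countable union of points and analytic arcs. An arc with
$k(t)$ constant contributes one frequency. On any other arc $k'(t)$ has countably
many zeros, so by~\eqref{slope} only countably many of its points carry a mode of
flux zero.
\end{proof}

\begin{lemma}\label{lem.finite}
If $k$ is regular, then the span of the modes is finite dimensional.
\end{lemma}
\begin{proof}
If not, then by~\eqref{FH} and definiteness there are $\beta_n\to\beta$ and
non-zero $p_n\in\ker(\cD(\beta_n)-k),$ with
$\langle c_zp_n,p_{n'}\rangle=0$ for $n\neq n'.$ Normalize $p_n$ in
$L^2(\rho<\rho_0+2).$ By local compactness and~\eqref{bessel}, a subsequence
converges locally to a solution $p\neq0,$ and smoothly near $\rho=\rho_1.$ If
$\beta\not\equiv\pm k,$ the tails are uniformly exponentially small. Then
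$p_n\to p$ in $L^2$ and $\langle c_zp,p\rangle=0,$ contrary to regularity.

Suppose that $\beta=k;$ the case $\beta=-k$ is symmetric. As $kL\notin\pi\bbZ,$ all
of $p_n$ converges in $L^2,$ except possibly for the restriction $q_n$ of the
coefficient $p^0_n$ to $\rho>\rho_1.$ It satisfies
$(\cD_y+\beta_nc_z)q_n=kq_n,$ where $\cD_y=c_0(D_y,0)$ anticommutes with $c_z.$
Using this equation in both slots of $\langle c_zq_n,q_{n'}\rangle,$ and
integrating by parts, we obtain
\begin{equation}\label{qq}
2k\langle c_zp_n,p_{n'}\rangle=(\beta_n+\beta_{n'})L\int_{\rho>\rho_1}
q_n\cdot\overline{q_{n'}}\,dy+T_{nn'}.
\end{equation}
Here $T_{nn'}$ consists of the convergent parts and a boundary term on
$\rho=\rho_1.$ It tends to the corresponding expression $T$ for $p,$ as
$n,n'\to\infty.$

Expand $q_n$ as in~\eqref{bessel}, with coefficients $a_{m,n}.$ The part with
$|m|\geq2$ converges in $L^2,$ by dominated convergence. For each $|m|\leq1$ pass to
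a subsequence along which either $a_{m,n}=0,$ or $a_{m,n}/|a_{m,n}|$ converges.
Then $\Re(a_{m,n}\cdot\overline{a_{m,n'}})\geq0$ for large $n,n'.$ As $E_m>0,$
Fatou's lemma applies to the real part of~\eqref{qq}, and gives
$$0\geq2kL\int_{\rho>\rho_1}|p^0|^2\,dy+T.$$
Hence $p\in L^2,$ and the right hand side equals
$2k\langle c_zp,p\rangle.$ This is positive by regularity, a contradiction.
\end{proof}

\subsection{A positive commutator in the fibers}
Fix a regular $k.$ By Lemma~\ref{lem.finite} there is a real trigonometric
polynomial $g,$ of period $2\pi/L,$ with $g(\pm k)=\pm1,$ which equals the sign of
the flux at the quasi-momentum of each mode. Let
$\tau=\min\{\frac14,k^{-1}\}$ and $\sigma(t)=\tau^{-1}\sin\tau t,$ and define
$$A_y=\sum_{n=1}^2\Re\big(\kappa y_n\,\sigma(D_{y_n})\big),\qquad
Q_y=i[\cD,A_y]=\sum_{n=1}^2\Re\big(c_0(\nabla(\kappa y_n))\,\sigma(D_{y_n})\big).$$
Here $\sigma(D_{y_n})$ is a difference quotient, and $A_y$ acts only in the vacuum
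region. The operator $Q_y$ is bounded. It satisfies the virial identity
\begin{equation}\label{virial}
\langle Q_yp,p\rangle=0\quad\text{for every eigenvector $p$ of }\cD(\beta).
\end{equation}
Indeed, this is clear if the coefficients of $A_y$ are cut off by a function of
$y/R,$ and the commutators converge strongly as $R\to\infty.$

\begin{lemma}\label{lem.fiber}
For each sufficiently small $\delta>0$ there are an open interval $I\ni k$ and a
constant $C_\delta>0$ such that
$$\langle(Q_y+\delta g(\beta)c_z)p,p\rangle\geq C_\delta\|p\|^2,$$
for all real $\beta$ and all $p$ in the spectral subspace of $\cD(\beta)$ for $I.$
All frequencies near $k$ are regular.
\end{lemma}
\begin{proof}
For large $\rho$ the operator $Q=Q_y+\delta g(\beta)c_z$ is a Fourier multiplier,
with $\xi_z\equiv\beta.$ By~\eqref{cliff}, when $|\xi|=k$ the compression of its
symbol to $\ker(c_0(\xi)-k)$ is the scalar
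\begin{equation}\label{symb}
k^{-1}\big[\xi_1\sigma(\xi_1)+\xi_2\sigma(\xi_2)+\delta\,\xi_zg(\xi_z)\big].
\end{equation}
The sum of the first two terms is comparable to $|\xi_y|^2,$ and the third is
positive near the poles $\xi=\pm ke_z.$ So for small $\delta$ this scalar has a
positive lower bound $C_0$ on the sphere.

If the inequality failed for every $I$ and $C_\delta,$ then by compactness in
$\beta$ we would find one $\beta,$ and unit vectors $p_n,$ with
$(\cD(\beta)-k)p_n\to0$ and $\limsup\langle Qp_n,p_n\rangle\leq0.$ Along a
subsequence $p_n=p+q_n,$ where $p\in\ker(\cD(\beta)-k)$ and
$q_n\rightharpoonup0.$ Then $q_n\to0$ locally, and
$(\cD_0(\beta)-k)\kappa q_n\to0.$ Using~\eqref{virial} and~\eqref{symb} we get
$$\langle Qp_n,p_n\rangle\geq\delta|\langle c_zp,p\rangle|+C_0\|q_n\|^2-o(1).$$
The lower limit of the right hand side is positive, whether or not $p=0.$ This
proves the inequality.

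For $k'\in I,$ the inequality and~\eqref{virial} show that
$g(\beta)\langle c_zp,p\rangle$ is positive definite on $\ker(\cD(\beta)-k').$ As
$\pm g(\pm k')>0$ for $k'$ near $k,$ these frequencies are regular.
\end{proof}

\section{Resolvent Estimates for a Straight Junction}\label{sec5}
In this section and the next $W$ is a straight junction of wave-guides $W_\pm,$
with operators $\cD_\pm$ and periods $L_\pm.$ The vacuum is included as a special
case. We write $G(\zeta)=(\cD-\zeta)^{-1}.$ Let $\cT(W)$ consist of $0,$ the
thresholds of $W_\pm,$ and the positive eigenvalues of $\cD.$

\begin{proposition}\label{prop.str}
The set $\cT(W)$ is closed and countable. Let $k\in(0,\infty)\setminus\cT(W)$ and
$\frac12<s\leq1.$
\begin{enumerate}
\item[(a)] The map $G(\zeta):L^2_s\to L^2_{-s}$ extends, continuously in norm, from
either half plane to a real neighborhood of $k.$ The limits $G(k\pm i0)$ take values
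in $\cB^*.$
\item[(b)] If $u\in\cB^*_0$ and $(\cD-k)u=f\in L^2_s,$ then
$\|u\|_{s-1}\lesssim\|f\|_s,$ locally uniformly in $k.$
\end{enumerate}
\end{proposition}

We use the following form of Mourre's theory. The three conclusions are due to
Mourre, Jensen and Perry~\cite{Mourre,JMP,JP,Jensen}; see also~\cite{ABG}.

\begin{theorem*}
Let $\cD$ and $A$ be self-adjoint. Assume that $\cD$ is of class $\cC^\infty(A),$
with all its iterated commutators with $A$ bounded, and that $i[\cD,A]$ is bounded
below by a positive constant on the spectral subspace of an open interval $I.$ Then,
for $s>\frac12,$ the operator $\langle A\rangle^{-s}G(\zeta)\langle A\rangle^{-s}$
extends, continuously in norm, from either half plane to $I.$ Moreover, locally
uniformly for $k\in I$ and for all $R\geq1,$
\begin{align}
\|\langle A/R\rangle^{-1}G(k\pm i0)\langle A\rangle^{-s}\|&\lesssim R^{1/2},
\label{M2}\\
\|\langle A\rangle^{s-1}\one_{\{\pm A\leq0\}}G(k\pm i0)\langle
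A\rangle^{-s}\|&\lesssim1.\label{M3}
\end{align}
\end{theorem*}

\subsection{The conjugate operator}
Let $k$ be regular for both guides. Choose $g_\pm$ as in Section~\ref{sec4},
measuring flux in the direction $e_z$ for both. Each $g_\pm(D_z)$ is a finite
linear combination of translations by multiples of $L_\pm.$ Let $z_0$ exceed twice
the longest of these. Choose a smooth $a_+(z),$ vanishing for $z\leq z_0$ and equal
to $z$ for large $z,$ and put $a_-(z)=-a_+(-z).$ We define
$$A=A_y+\delta A_z,\qquad A_z=\sum_\pm\Re\big(a_\pm(z)g_\pm(D_z)\big).$$
Conjugate operators that follow the group velocity in the Floquet variable were
introduced by G\'erard and Nier~\cite{GN}, and those made from difference quotients
are familiar from lattice models~\cite{BS}.

The operator $A$ is a finite sum of terms $a(x)T.$ Here $a$ is Lipschitz, and $T$
is a translation that leaves $W$ unchanged near $\supp a.$ Thus $A$ commutes with
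$W,$ and is symmetric for both the weighted and the standard inner products. Both
$A$ and $[A,\langle x\rangle]$ are $O(\langle x\rangle).$ By Nelson's commutator
theorem~\cite[Thm.~X.37]{RS}, $A$ is essentially self-adjoint on
$\bigcap_tL^2_t.$ By interpolation,
\begin{equation}\label{weights}
\langle A\rangle^s\langle x\rangle^{-s}\text{ is bounded for }0\leq s\leq1,
\qquad\text{and}\qquad\|\langle A/R\rangle\one_{B_R}\|\lesssim1.
\end{equation}
The commutator is the bounded operator
$$Q=i[\cD,A]=Q_y+\delta Q_z,\qquad
Q_z=c_z\sum_\pm\Re\big(a'_\pm(z)g_\pm(D_z)\big).$$
The higher commutators are also bounded. Indeed, $A_z$ commutes with $A_y,$ $Q_y$
and $c_z,$ and $A_y$ commutes with $Q_z.$ Within each of the variables $y$ and $z$ we
use
$$[bT,aT']=\big(b\,(Ta-a)-a\,(T'b-b)\big)TT'.$$
If $a$ is a symbol of order $1$ and $b$ one of order $0,$ the new coefficient is again
of order $0.$ Since $(\cD-i)^{-1}$ preserves the core $\bigcap_tL^2_t,$ these
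computations show that $\cD$ is of class $\cC^\infty(A).$

\begin{lemma}\label{lem.mourre}
For small $\delta>0$ there is a $C_1>0$ with the following property. If
$\|u_n\|=1,$ $u_n\rightharpoonup0$ and $(\cD-k)u_n\to0,$ then
$\liminf\langle Qu_n,u_n\rangle\geq C_1.$
\end{lemma}
\begin{proof}
As $u_n\to0$ locally, there are $R_n\to\infty$ with $\|u_n\|_{L^2(B_{R_n})}\to0.$
Let $\theta\in\cC_c^\infty(-\frac12,\frac12)$ equal $1$ near $0.$ Then
$v_n=\kappa\,\theta(z/R_n)u_n$ satisfies $(\cD_0-k)v_n\to0,$ so its Fourier transform
concentrates on $|\xi|=k.$ For $|\xi_y|\leq k/2$ it concentrates on intervals in
$\xi_z$ whose lengths tend to zero. By the Cauchy--Schwarz inequality in $\xi_z,$
$$\|\one_{\{|z|<2M\}}\one_{\{|D_y|\leq k/2\}}v_n\|\to0$$
for each fixed $M.$ This remains true for $M=M_n=o(R_n),$ if $M_n\to\infty$ slowly
enough.

Take a smooth partition $\theta_-^2+\theta_0^2+\theta_+^2=1$ in the variable
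$z/M_n,$ with $\theta_\pm$ supported in $\pm z>M_n$ and $\theta_0$ in $|z|<2M_n.$
The commutators of these functions with $Q$ and $\cD$ are $O(1/M_n),$ so
$$\langle Qu_n,u_n\rangle=\sum_{\iota\in\{-,0,+\}}
\langle Q\theta_\iota u_n,\theta_\iota u_n\rangle+o(1).$$
We have $(\cD_\pm-k)\theta_\pm u_n\to0,$ and $Q$ acts on $\theta_\pm u_n$ as
$Q_y+\delta g_\pm(D_z)c_z.$ The Floquet transform and Lemma~\ref{lem.fiber} bound
these two terms below by a positive multiple of $\|\theta_\pm u_n\|^2,$ up to
$o(1).$

The field $\theta_0u_n=\theta_0v_n+o(1)$ is an approximate eigenvector of $\cD_0.$
It tends to zero in every tube, and its frequencies concentrate in
$|\xi_y|\geq k/2.$ By~\eqref{symb}, $Q_y$ contributes at least
$C_2\|\theta_0u_n\|^2-o(1),$ with $C_2>0$ independent of $\delta.$ This dominates
the contribution of $\delta Q_z$ when $\delta$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.str}}
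The proof of~\eqref{virial} shows that $\langle Qu,u\rangle=0$ for every
eigenvector of $\cD.$ By Lemma~\ref{lem.mourre} the eigenvalues cannot accumulate at
a frequency that is regular for both guides. With Proposition~\ref{prop.modes} this
shows that $\cT(W)$ is closed and countable.

If $k\notin\cT(W),$ every bounded sequence with $(\cD-k)u_n\to0$ tends weakly to
zero. Hence $Q\geq C_1/2$ on the spectral subspace of a small interval about $k,$ and
the quoted theorem applies. Part (a) follows from it and~\eqref{weights}.

For part (b) let $h\in L^2_1,$ and apply~\eqref{green2} to $u$ and
$v=G(k\mp i0)h.$ The left hand side vanishes, because $u\in\cB^*_0.$ Hence
$u=G(k\pm i0)f$ for \emph{both} signs, and
$$u=\one_{\{A\leq0\}}G(k+i0)f+\one_{\{A>0\}}G(k-i0)f.$$
Now~\eqref{M3} and~\eqref{weights} give
$\|u\|_{s-1}\lesssim\|\langle A\rangle^{s-1}u\|\lesssim\|f\|_s.$\qed

\section{Outgoing Estimates for a Straight Junction}\label{sec6}
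\begin{proposition}\label{prop.out}
If $k\in(0,\infty)\setminus\cT(W)$ and $f\in L^2_s,$ $s>\frac12,$ then
$u=G(k+i0)f$ is outgoing. Its radiation part is dispersed from every line through
the origin.
\end{proposition}

We may assume that $s\leq1.$ The proof occupies the next three subsections. We
extract the guided part, show that it contains no incoming modes, and then analyze
the remainder.

\subsection{The guided part}
We work in $z>0,$ with $L=L_+.$ For a mode $\phi$ of $W_+$ and $n\in\bbZ$ set
$$\Phi_n(v,\phi)=\frac1L\int_{nL<z<(n+1)L}(c_zv,\phi)\,dx.$$
By~\eqref{decay} this converges for $v\in\cB^*.$ Let $\theta(z)$ be the piecewise
linear function that rises from $0$ to $1$ on the $n$th cell and returns to $0$ on
a later cell $n'.$ The estimate~\eqref{decay} also justifies using it
in~\eqref{green}, which gives
$$\Phi_n(u,\phi)-\Phi_{n'}(u,\phi)=-i\langle\theta f,\phi\rangle.$$
Thus $\Phi_n(u,\phi)$ converges as $n\to\infty.$ For two modes the same identity
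shows that $\Phi_n(\phi',\phi)$ is independent of $n,$ and so vanishes if their
quasi-momenta differ. By regularity this form is non-degenerate on the span of the
modes. There is therefore a finite sum of modes, $\phi_+,$ such that $w=u-\phi_+$
satisfies
\begin{equation}\label{amp}
\lim_{n\to\infty}\Phi_n(w,\phi)=0\quad\text{for every mode }\phi.
\end{equation}

\begin{lemma}\label{lem.disp}
The field $\one_{\{z>0\}}w$ is dispersed from the axis.
\end{lemma}
\begin{proof}
Let $\{\phi_m\}$ be a basis of modes. For any $M,\epsilon>0$ there is a $C$ such
that, for $|\beta|\leq\pi/L$ and $p\in\Dom\cD_+(\beta),$
$$\|\one_{\{\rho<M\}}p\|^2\leq\epsilon\|p\|^2+C\|(\cD_+(\beta)-k)p\|^2+
C\sum_m|\Phi_0(e^{i\beta z}p,\phi_m)|^2.$$
Otherwise local compactness produces a mode $\phi$ with $\Phi_0(\phi,\phi_m)=0$ for
all $m,$ contrary to regularity. Integrating in $\beta$ we obtain, for
$v\in\Dom\cD_+,$
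\begin{equation}\label{rage}
\|\one_{\{\rho<M\}}v\|^2\leq\epsilon\|v\|^2+C\|(\cD_+-k)v\|^2+
C'\sum_{m,n}|\Phi_n(v,\phi_m)|^2.
\end{equation}
We apply this to $v=\theta(x/R)w,$ where $\theta\in\cC^\infty_c(\{z>0\})$ equals $1$
near $\{y=0,\ 1\leq z\leq2\}.$ Then $\|v\|^2=O(R),$ and $(\cD_+-k)v\to0.$ Only
$O(R)$ values of $n$ occur, all comparable to $R.$ For these,
$$|\Phi_n(v,\phi_m)-\theta(0,nL/R)\Phi_n(w,\phi_m)|\lesssim
\|\langle y/R\rangle^{-3/4}w\|_{n}\,
\big\|\langle y\rangle^{3/4}\min\{1,\langle y\rangle/R\}\phi_m\big\|_{n},$$
where in this formula $\|\cdot\|_n$ is the $L^2$-norm on the $n$th cell. The last
factor is independent of $n,$ and tends to zero by~\eqref{decay}. The squares of the
first factor sum to $O(R),$ because $w\in\cB^*.$ With~\eqref{amp} this shows that the
sum in~\eqref{rage} is $o(R).$ As $\epsilon$ is arbitrary, the integral of $|w|^2$
over $\{\rho<M,\ R<z<2R\}$ is $o(R).$ Summing over dyadic $R$ proves the lemma.
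\end{proof}

The same construction in $z<0$ gives $\phi_-.$ From now on
$$w=u-\one_{\{z>0\}}\phi_+-\one_{\{z<0\}}\phi_-.$$
This field is dispersed from the axis, and $u-w$ is confined to it.

\subsection{Absence of incoming waves}
For $\pm z>0$ define
$$a(x,\xi)=y_1\sigma(\xi_1)+y_2\sigma(\xi_2)+\delta z\,g_\pm(\xi_z).$$

\begin{lemma}\label{lem.in}
Let $b_1\in\cC_c^\infty(\{z\neq0\})$ and $b_2\in\cC^\infty(\bbR^3)$ be real, with all
derivatives of $b_2$ bounded. Suppose that $|a+\lambda|\leq\lambda/4$ on
$\supp b_1\times\supp b_2,$ for some $\lambda>0.$ Then
$\|b_2(D)b_1(x/R)u\|=o(R^{1/2}).$
\end{lemma}
\begin{proof}
We use the standard inner product. Let $X=b_1(x/R)b_2(D).$ On fields supported where
$|x|\lesssim R$ and $|z|\gtrsim R,$ the operators $A/R$ and $a(x/R,D)$ differ by
$O(1/R)$ in norm. The semiclassical calculus~\cite[Ch.~4--5]{Zw}, with parameter
$1/R,$ gives
$$\limsup_{R\to\infty}\|(A/R+\lambda)^nX\|\leq(\lambda/4)^n\sup|b_1b_2|
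\quad\text{for every }n.$$
For $t>-\lambda/2$ and $n\geq1$ we have
$\langle t\rangle\leq C(2|t+\lambda|/\lambda)^n,$ with $C$ independent of $n.$
Letting $n\to\infty$ we see that
$\|\langle A/R\rangle\one_{\{A>-\lambda R/2\}}X\|\to0.$ As $\langle A/R\rangle X$ is
uniformly bounded,
$$\|X^*u\|\leq o(1)\|\langle A/R\rangle^{-1}u\|+
C\|\langle A/R\rangle^{-1}\one_{\{A\leq-\lambda R/2\}}u\|.$$
The first term is $o(R^{1/2})$ by~\eqref{M2}, and the second is $O(R^{1-s})$
by~\eqref{M3}.
\end{proof}

Suppose that $\beta$ is the quasi-momentum of an incoming mode of $W_+,$ so that
$g_+(\beta)=-1.$ Let $\phi^\beta$ be the part of $\phi_+$ with this quasi-momentum.
Choose $b_1$ supported near the point $e_z$ and equal to $1$ there. Choose
$b_2(\xi_z)$ of period $2\pi/L_+,$ with $b_2(\beta)=1,$ supported near
$\beta+(2\pi/L_+)\bbZ.$ If the supports are small, Lemma~\ref{lem.in} applies with
$\lambda=\delta.$ In each tube
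$$b_2(D_z)b_1(x/R)u=b_1(x/R)\phi^\beta+o(R^{1/2}),$$
because $w$ is dispersed. Hence $\phi^\beta=0.$ In $z<0$ the incoming modes have
$g_-(\beta)=1,$ so again $a<0,$ and the same argument applies. Only outgoing modes
occur in $\phi_\pm.$

\subsection{The radiation part}
We have
\begin{equation}\label{ext}
(\cD_0-k)\kappa u=\kappa f+F,\qquad F=[\cD_0,\kappa]u.
\end{equation}
The field $F\in\cB^*$ is supported in a tube. Thus the right hand side of~\eqref{ext}
is confined, as is $\kappa u-w.$ Let $\psi_0\in\cC_c^\infty(\bbR^3)$ equal $1$ near
the sphere $|\xi|=k.$ The kernel of $(1-\psi_0(D))(\cD_0-k)^{-1}$ is integrable
against every power of $r.$ It follows that $(1-\psi_0(D))w$ and
$(\cD_0-k)\psi_0(D)w$ are both confined and dispersed, so that
\begin{equation}\label{shell}
(1-\psi_0(D))w\in\cB^*_0,\qquad(\cD_0-k)\psi_0(D)w\in\cB^*_0.
\end{equation}

\begin{lemma}\label{lem.far}
Let $|\xi^0|=k$ and $\xi^0\neq\pm ke_z.$ If $\psi\in\cC^\infty_c(\bbR^3)$ is supported
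close to $\xi^0,$ there is a $b\in L^2(S^2)$ with
$\psi(D)w-b(\hx)e^{ikr}/r\in\cB^*_0.$
\end{lemma}
\begin{proof}
We can assume that $\xi^0_1>0.$ Let $G_0(\zeta)=(\cD_0-\zeta)^{-1},$ and let
$K^\pm_\epsilon$ be the convolution kernel of $\psi(D)G_0(k\pm i\epsilon).$ For
$\zeta=k\pm i\epsilon$ we have
$$G_0(\zeta)=\pm i(\cD_0+\zeta)\int_0^\infty e^{\pm it(\Delta+\zeta^2)}dt.$$
Integration by parts in $\xi$ shows that the $K^\pm_\epsilon$ are polynomially
bounded, and converge locally uniformly to kernels $K^\pm.$ It also shows that they
decay rapidly outside a narrow cone about $\pm\xi^0,$ uniformly in $\epsilon.$ These
cones do not contain $\pm e_z.$

Put $u_\epsilon=G(k+i\epsilon)f$ and $F_\epsilon=[\cD_0,\kappa]u_\epsilon.$ Then
$\kappa u_\epsilon=G_0(k+i\epsilon)(\kappa f+F_\epsilon).$ As $F_\epsilon\to F$ in
$L^2_{-s},$ with supports in a fixed tube, we may pass to the limit:
$$\psi(D)\kappa u=G_0(k+i0)\psi(D)\kappa f+K^+*F.$$
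Let $h=(K^+-K^-)*F.$ For $x'\in\supp F,$ the kernel $K^+(x-x')$ decays rapidly in
$|x-x'|$ if $y_1\leq0,$ and $K^-(x-x')$ does so if $y_1>0.$ Hence
$K^+*F-\one_{\{y_1>0\}}h$ is confined.

Next we show that $h$ is a Herglotz wave. The identity
$\epsilon\|u_\epsilon\|^2=\Im\langle u_\epsilon,f\rangle,$ and its analogue for
$G_0,$ give $\|G_0(k+i\epsilon)F_\epsilon\|=O(\epsilon^{-1/2}).$ For a test function
$v,$ the resolvent identity then gives
$$|\langle h,v\rangle|\leq\limsup_{\epsilon\to0}2\epsilon\,
\|G_0(k+i\epsilon)F_\epsilon\|\,\|G_0(k+i\epsilon)\overline\psi(D)v\|
\lesssim\|\hat v\|_{L^2(|\xi|=k)}.$$
Thus $h=\int_{S^2}e^{ikx\cdot e}b_0(e)\,de,$ with $b_0\in L^2(S^2)$ supported near
$\xi^0/k.$ By~\cite{AH}, see also~\cite[Ch.~XIV]{Ho},
$$h-\frac{2\pi}{ikr}\big(e^{ikr}b_0(\hx)-e^{-ikr}b_0(-\hx)\big)\in\cB^*_0,$$
and $G_0(k+i0)$ maps $L^2_s$ to fields of the form $b'(\hx)e^{ikr}/r,$ with
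$b'\in L^2(S^2),$ modulo $\cB^*_0.$ The term $b_0(-\hx)$ vanishes in $y_1>0.$
Altogether $\psi(D)w-b(\hx)e^{ikr}/r$ is confined, for some $b\in L^2(S^2).$ It is
also dispersed, so it belongs to $\cB^*_0.$
\end{proof}

It remains to treat the grazing frequencies $\pm ke_z.$ Any sequence $R\to\infty$
has a subsequence along which $w$ has a semiclassical measure~\cite[Ch.~5]{Zw}:
$$\frac1R\|b(x/R,D)w\|^2\to\int|b|^2\,d\mathfrak m,\qquad
b\in\cC_c^\infty(\bbR^3\times\bbR^3).$$
We may assume that $u$ also has a measure $\mathfrak m_u.$ As $w$ is dispersed and
$u-w$ is confined, $\mathfrak m\leq\mathfrak m_u,$ with equality off the axis. There
is no mass at $x=0,$ since $w\in\cB^*.$ By~\eqref{shell} no mass escapes to large
$\xi,$ and $\mathfrak m$ is carried by $|\xi|=k.$ By Lemma~\ref{lem.far} the part of
$\mathfrak m$ with $\xi\neq\pm ke_z$ is carried by $\xi=k\hx,$ and is absolutely
continuous in $\hx.$

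At a point $(x,ke_z)$ with $z<0$ we have $a=\delta z<0.$ By Lemma~\ref{lem.in},
$\mathfrak m$ vanishes near this point. Off the tube
$(-\Delta-k^2)u=(\cD_0+k)f,$ and the norm of $f$ on the shell $r\sim R$ is
$o(R^{-1/2}).$ Therefore, away from the axis, $\mathfrak m$ is invariant under the
flow $x\mapsto x+t\xi,$ see~\cite[\S5.2]{Zw}. Every line parallel to the axis enters
$z<0.$ The part of $\mathfrak m$ with $\xi=ke_z$ is thus carried by the positive half
of the axis, where again $\xi=k\hx.$ The frequency $-ke_z$ is treated in the same way.

We have shown that every such $\mathfrak m$ is carried by $\xi=k\hx.$
By~\eqref{shell},
$$(1-c_0(\hx))w=k^{-1}c_0(D-k\hx)\psi_0(D)w\quad\text{modulo }\cB^*_0,$$
and so~\eqref{SM2} holds. We have also shown that $\mathfrak m$ gives no mass to any
line through the origin other than the axis. After rescaling by $R,$ a tube about
such a line shrinks to the line, so $w$ is dispersed from it. This completes the
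proof of Proposition~\ref{prop.out}.\qed

\section{Proof of Theorem~\ref{thm2}}\label{sec7}
We return to the network, and set $\cT=\bigcup_{j=1}^N\cT(W_j)\cup\{0\}.$ This set is
closed and countable. Propositions~\ref{prop.str} and~\ref{prop.out} apply to each of
$\cD_0,\cD_1,\dots,\cD_N$ at every $k\in(0,\infty)\setminus\cT.$

\subsection{Uniqueness}
Let $k\in(0,\infty)\setminus\cT,$ and let $u$ be an outgoing solution of
$(\cD-k)u=0.$ By Lemma~\ref{lem.power}, $u\in\cB^*_0.$ Decompose $u$ as in
Proposition~\ref{prop.dec}. The maps $u\mapsto u_j$ are bounded on every $L^2_t,$ so
$u_j\in\cB^*_0.$ If $u\in L^2_t,$ with $-\frac58<t\leq-\frac18,$ then
$g_j\in L^2_s$ for $s=t+\frac98\in(\frac12,1].$ Proposition~\ref{prop.str}(b) gives
$$\|u\|_{t+1/8}\lesssim\|u\|_t.$$
Starting from $t=-\frac9{16},$ after finitely many steps we obtain $u\in L^2,$ and
\begin{equation}\label{L2}
\|u\|_0\lesssim\|u\|_{-1/8},
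\end{equation}
locally uniformly in $k.$ Conversely, an $L^2$-solution is outgoing, with no guided
part.

Suppose that there were orthonormal eigenvectors with eigenvalues tending to a point
of $(0,\infty)\setminus\cT.$ By local compactness they would tend to zero in
$L^2_{-1/8},$ contradicting~\eqref{L2}. This proves part (a). It also shows that $\cE$
is closed and countable, and gives the uniqueness in part (c).

\subsection{Existence}
It suffices to treat $\frac12<s<\frac9{16}.$ Then $t=s-\frac98<-s.$ Let
$\zeta_n\to k\in(0,\infty)\setminus\cE,$ with $\Im\zeta_n>0,$ and let $f_n\to f$ in
$L^2_s.$ Suppose that $u^n=(\cD-\zeta_n)^{-1}f_n$ is bounded in $L^2_{-s}.$ We claim
that a subsequence converges in $L^2_{-s}$ to an outgoing solution of
$(\cD-k)u=f.$

By local compactness a subsequence converges in $L^2_t.$ By
Proposition~\ref{prop.dec} the corresponding terms $u^n_\flat$ and $g^n_j$ converge in
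$L^2_s,$ to $u_\flat$ and $g_j.$ Since $u^n\in L^2,$ we have $u^n_j\in L^2,$ and hence
$u^n_j=(\cD_j-\zeta_n)^{-1}g^n_j.$ Proposition~\ref{prop.str}(a) shows that $u^n$
converges in $L^2_{-s}$ to
\begin{equation}\label{repr}
u=u_\flat+\sum_{j=0}^N(\cD_j-k-i0)^{-1}g_j.
\end{equation}
By Proposition~\ref{prop.out} each term of the sum consists of outgoing modes on its
own channels, and a radiation part that satisfies~\eqref{SM2} and is dispersed from
all the axes. As $u_\flat\in L^2,$ the field $u$ is outgoing. This proves the claim.

If the resolvent were unbounded from $L^2_s$ to $L^2_{-s}$ as $\zeta\to k,$ we could
arrange that $\|u^n\|_{-s}=1$ and $f_n\to0.$ The claim would give a non-zero outgoing
solution of $(\cD-k)u=0,$ which is impossible for $k\notin\cE.$ So the resolvent is
bounded near $k.$ By the claim and uniqueness, $(\cD-\zeta)^{-1}f$ converges to the
outgoing solution as $\zeta\to k.$ This proves part (c), and shows that the extended
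resolvent is strongly continuous. For $\frac12<s'<s$ the operator
$(\cD-i)^{-1}:L^2_s\to L^2_{s'}$ is compact, so the identity
$$(\cD-\zeta)^{-1}=(\cD-i)^{-1}+(\zeta-i)(\cD-\zeta)^{-1}(\cD-i)^{-1}$$
improves strong continuity to norm continuity. This is part (b).

By part (b) and Stone's formula the spectrum is absolutely continuous in
$(0,\infty)\setminus\cE,$ and a countable set supports no continuous measure. The
operator $(-1)^{\deg}$ is unitary and anticommutes with $\cD,$ so the same holds on
the negative axis. This proves part (d).\qed

\section{Concluding Remarks}
We have shown that scattering by a network of open periodic wave-guides in $\bbR^3$ is
well posed outside a closed, countable set of frequencies, with a radiation condition
of classical form. The thresholds do not depend on the angles between the axes, so the
rays trapped by Bragg diffraction contribute none. The representation~\eqref{repr}
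expresses the solution through the outgoing resolvents of the separate axes, with
sources that decay at a short range rate. This suggests a route to Fredholm integral
equations, like those of~\cite{EpI}, for general networks.

Several questions are not settled here. We do not exclude trapped modes, or describe
the solution at the frequencies in $\cT.$ Our estimates at infinity hold in the mean,
and we do not prove pointwise expansions like those of~\cite{EpII}. Finally,
Proposition~\ref{prop.dec} depends on the azimuthal spreading of scattered waves, which
has no planar analogue. Planar networks with non-collinear periodic channels are not
covered by this method.

\end{document}
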